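# ALL FINITELY PRESENTED GROUPS AS GROUPS OF EXOTIC CONTACT MAPPING CLASSES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Every sphere of odd dimension at least seven has a Stein fillable contact structure whose contact mapping class group contains all finitely presented groups. The contactomorphisms involved are formally trivial, hence smoothly isotopic to the identity, and they remain distinct up to symplectic pseudo-isotopy. The same holds for every Liouville fillable or hypertight manifold of these dimensions after a modification inside a ball. In dimension five we obtain free groups on the sphere, and all finitely presented groups on a suitable Stein fillable manifold. We deduce that the finitely generated subgroups of contact mapping class groups of closed manifolds are exactly the recursively presented ones.

## 1. INTRODUCTION

In [MN16], Massot and Niederkrüger constructed closed contact manifolds $(M,\xi)$, of any odd dimension at least three, for which $\pi_0\mathrm{Diff}(M,\xi)\to\pi_0\mathrm{Diff}(M)$ is not injective. Their contactomorphisms generate finite cyclic groups and stay non-trivial up to symplectic pseudo-isotopy. Gironella [Gir18] then found infinite cyclic subgroups of the kernel. His classes are detected by homotopy theory, and he asked for formally trivial classes of infinite order. In dimension three these were found by Fernández and Muñoz-Echániz [FM22]. We know of no earlier example on a closed manifold of higher dimension. Larger groups have appeared in neighboring settings: braid groups for some non-compact contact manifolds [LZ15], and right-angled Artin groups for symplectic mapping classes of Weinstein domains [Kea17].

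The aim of this paper is to determine which finitely generated groups occur, in each dimension at least five. Contact structures are cooriented, contactomorphisms preserve coorientations, and $M$ is always connected.

**Definition.** A contactomorphism $\varphi$ of $(M,\xi)$ is **formally trivial** if there is a smooth isotopy $\varphi_s$ from the identity to $\varphi$ such that the loop $\varphi_s^*\xi$ is contractible among almost contact structures. A homomorphism $\rho\colon\Gamma\to\pi_0\mathrm{Diff}(M,\xi)$ is an **exotic embedding** if every $\rho(g)$ is formally trivial and no $\rho(g)$ with $g\neq1$ is symplectically pseudo-isotopic to the identity.

Contact isotopy implies symplectic pseudo-isotopy [MN16, Observation 2.1], so the definition makes sense and exotic embeddings are injective. Recall that $\xi$ is **hypertight** if one of its Reeb fields has no contractible closed orbit.

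**Theorem 1.1.** *Let $(M,\xi)$ be a closed contact manifold of dimension $2n-1\geq5$ which is Liouville fillable or hypertight. There is a contact structure $\xi'$ on $M$, equal to $\xi$ outside a ball and homotopic to $\xi$ as an almost contact structure, with the following properties.*

(a) *If $n\geq4$, every finitely generated recursively presented group has an exotic embedding into $\pi_0\mathrm{Diff}(M,\xi')$.*

(b) *If $n=3$, the free group of countably infinite rank has such an embedding.*

*If $\xi$ is Liouville or Stein fillable, then so is $\xi'$.*

This applies to spheres and to the manifolds of [MN16] of dimension at least five, and it answers Gironella's question in all these dimensions. By the Novikov–Boone theorem, it also gives finitely many formally trivial contactomorphisms of a Stein fillable $\mathbb S^7$ such that no algorithm decides which words in them are contact isotopic to the identity. The list of finitely generated groups in (a) cannot be enlarged.

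**Theorem 1.2.** *For any closed contact manifold $(M,\xi)$, every finitely generated subgroup of $\pi_0\mathrm{Diff}(M,\xi)$ is recursively presented.*

A fundamental group gives a second source of exotic classes. It is available in dimension five, and it also extends the statement about conjugacy in [MN16].

**Theorem 1.3.** *Suppose that $(M,\xi)$ is Stein fillable of dimension at least five, that $c_1(\xi)=0$, and that $\pi_1(M)$ has trivial center. Then $\pi_1(M)$ has an exotic embedding into $\pi_0\mathrm{Diff}(M,\xi')$, with $\xi'$ as constructed for Theorem 1.1. Each non-trivial class in the image has a representative which is conjugate to an element of the identity component of $\mathrm{Diff}(M,\xi')$ by a diffeomorphism, but not by a contactomorphism.*

**Corollary 1.4.** *In each odd dimension at least five there is a Stein fillable manifold $(M,\xi')$ such that the following are equivalent for a finitely generated group $\Gamma$:*

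1. *$\Gamma$ is recursively presented;*
2. *$\Gamma$ embeds into the contact mapping class group of some closed contact manifold;*
3. *$\Gamma$ has an exotic embedding into $\pi_0\mathrm{Diff}(M,\xi')$.*

For Theorem 1.1 we let a group act, up to isotopy, on a connected sum $N$ by dragging one summand around the other. We lift this action to $T^*N$ and attach Weinstein handles, away from its support, until the boundary is a sphere. The handles kill $\pi_1(N)$, but holomorphic annuli with one boundary component on $N$ still detect it.

Hiding a fundamental group by attaching handles to the cotangent bundle of a homology sphere is an idea of Seidel [Sei08, Section 6], developed by McLean [McL11]. They used it to distinguish manifolds. The annulus between the zero section and a shifted conormal bundle is familiar from open Gromov–Witten theory, see [ES21], and deformation arguments for annuli between disjoint Lagrangians appear in [GL00]. Our treatment of hypertight ends follows [Hof93] and [MN16].

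**Outline.** Section 2 reduces the obstruction to pseudo-isotopies to a statement on compactly supported symplectomorphisms, which is proved in Section 3. Section 4 builds the contact spheres. Section 5 proves Theorems 1.1 and 1.3 and Corollary 1.4. Theorem 1.2 is independent of the rest and is proved in the appendix.

**About the hypotheses.** The fillable case of Theorem 1.1 fails in dimension three, because $\mathbb S^3$ has a unique tight structure and its contactomorphism group is connected [Eli92]. Our construction needs some assumption on $\xi$, see Remark 5.2. We do not know whether (a) holds on $\mathbb S^5$, and we make no claim about the standard contact spheres.

## 2. FROM PSEUDO-ISOTOPIES TO COMPACTLY SUPPORTED SYMPLECTOMORPHISMS

In this section we state our obstruction to pseudo-isotopies and reduce it to a result about annuli.

Let $\alpha$ be a contact form on a closed manifold $Y$. A contactomorphism with $\varphi^*\alpha=e^h\alpha$ lifts to the symplectomorphism $\hat\varphi(t,z)=(t-h(z),\varphi(z))$ of $(\mathbb R\times Y,d(e^t\alpha))$. Following [CE12, Section 14.5] and [MN16], $\varphi$ is **symplectically pseudo-isotopic to the identity** if some symplectomorphism of $\mathbb R\times Y$ equals the identity for $t\ll0$ and $\hat\varphi$ for $t\gg0$.

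In this section and the next, $(E,\omega=d\lambda)$ is the completion of a compact exact symplectic cobordism of dimension $2n$. It has a positive end $([0,\infty)\times Y,e^t\alpha)$ and a possibly empty negative end $((-\infty,0]\times Z,e^t\alpha_-)$. We assume that $\alpha_-$ has no contractible closed Reeb orbit. We fix a closed connected oriented Lagrangian $N\subset E$ with $\lambda|_{TN}=0$.

**Definition.** An open set $V\subset N$ is **exposed** if its inclusion extends to an embedding $T^*V\to E$ which pulls $\lambda$ back to the canonical form and is proper over each compact subset of $V$.

Such an embedding commutes with the Liouville flows. Hence $T^*V$ meets $N$ only in $V$ and misses the negative end, and the cosphere bundle $S^*V$ is an open subset of $Y$. The cotangent lift of $f\in\mathrm{Diff}_c(V)$ extends by the identity to a symplectomorphism $\Phi_f$ of $E$. Far in the positive end, $\Phi_f$ is the lift of a contactomorphism $\varphi_f$ of $Y$ supported in $S^*V$. The map $f\mapsto\varphi_f$ is a homomorphism and takes isotopies to contact isotopies.

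**Theorem 2.1.** *Let $V$ be exposed and let $f\in\mathrm{Diff}_c(V)$. If $\varphi_f$ is symplectically pseudo-isotopic to the identity, then $f\circ c$ is freely homotopic to $c$ in $N$ for every embedded loop $c$ in $V$.*

The homotopy takes place in $N$, so the statement has content even when $E$ is simply connected. The first step is a variant of [MN16, Lemma 2.4].

**Lemma 2.2.** *Let $\Phi$ be a symplectomorphism of $E$ which equals the identity far in the negative end and $\hat\varphi$ far in the positive end. If $\varphi$ is symplectically pseudo-isotopic to the identity, then for each compact $K\subset E$ there is a compactly supported symplectomorphism $\psi$ with $\psi|_K=\Phi|_K$.*

*Proof.* Let $F$ be a pseudo-isotopy inducing $\varphi$. Conjugating by a translation, we can arrange that $F$ is the identity for $t\leq T$, with $T$ as large as we wish. Then $F$ extends by the identity from the positive end to $E$, and it fixes $\Phi(K)$ pointwise. Take $\psi=F^{-1}\circ\Phi$. □

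Let $c$ be an embedded loop in an exposed set $V$, and suppose it is not contractible in $N$. Choose a tubular neighborhood $\mathbb R/\mathbb Z\times\mathbb R^{n-1}\subset V$ of $c$, with coordinates $(\theta,x)$ and dual coordinates $(p,y)$, so that $\lambda=p\,d\theta+y\,dx$. For $a\geq0$ consider the shifted conormal bundle
$$L_a=\{p=a,\ x=0\}.$$
It is a properly embedded Lagrangian on which $\lambda$ restricts to $a\,d\theta$. We have $L_0\cap N=c$, while $L_a\cap N=\varnothing$ for $a>0$. As $a\to\infty$, $L_a$ leaves every compact set. Let $\mathbb A=[0,1]\times\mathbb R/\mathbb Z$, with coordinates $(s,\tau)$ and boundary circles $\partial_0,\partial_1$, and define
$$u_a\colon(\mathbb A,\partial_0,\partial_1)\to(E,N,L_a),\qquad \theta=\tau,\quad p=as,\quad x=y=0 .$$

**Theorem 2.3.** *Let $\psi$ be a compactly supported symplectomorphism of $E$ with $\psi(N)=N$. Let $A>0$ be such that $L_A$ misses the support of $\psi$. Then $\psi\circ u_A$ and $u_A$ are homotopic as maps $(\mathbb A,\partial_0,\partial_1)\to(E,N,L_A)$.*

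Theorem 2.1 follows at once. There is nothing to prove if $c$ is contractible in $N$. Otherwise, Lemma 2.2 gives a compactly supported $\psi$ with $\psi|_N=f$, and we restrict the homotopy of Theorem 2.3 to $\partial_0$.

## 3. FROM HOLOMORPHIC ANNULI TO INVARIANT HOMOTOPY CLASSES

We prove Theorem 2.3 by counting annuli between $N$ and $L_a$. Their area $a$ is the smallest positive period of $\lambda$ on $L_a$, which prevents bubbling. The count is therefore independent of $a$. For small $a$ it can be computed by hand, and for $a=A$ it is invariant under $\psi$.

Fix a compatible almost complex structure $J_0$ on $E$ with the following properties:

- it is translation invariant on both ends;
- on the negative end it preserves $\ker\alpha_-$ and maps $\partial_t$ to the Reeb field;
- on a small neighborhood $\Omega=\{|p|,|x|,|y|\leq\varepsilon\}$ of $c$, it satisfies $J_0\partial_p=\partial_\theta$ and $J_0\partial_{y_i}=\partial_{x_i}$.

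Let $\mathcal J$ be the space of compatible structures which equal $J_0$ outside a compact set. Unless stated otherwise, distances refer to $\omega(\cdot,J_0\cdot)$.

For $a>0$, let $\mathcal B_a$ be the Banach manifold of $W^{1,3}$-maps $u\colon(\mathbb A,\partial_0,\partial_1)\to(E,N,L_a)$ such that $u|_{\partial_0}$ is not contractible in $N$, the map $\theta\circ u|_{\partial_1}$ has degree one, and $\theta(u(1,0))=0$. For $J\in\mathcal J$ set
$$\mathcal M(a,J)=\{(R,u)\in(0,\infty)\times\mathcal B_a\mid \partial_su+R\,J\partial_\tau u=0\}.$$
Here $R$ is the conformal modulus of the domain. By Stokes' formula, every solution satisfies
$$a=\int_{\mathbb A}u^*\omega=R\int_{\mathbb A}|\partial_\tau u|_J^2=\frac1R\int_{\mathbb A}|\partial_su|_J^2. \tag{3.1}$$

**Proposition 3.1.** *Let $0<a_0\leq a_1$, and let $(J_\nu)_{\nu\in[0,1]}$ be a path in $\mathcal J$ which is constant outside a compact set. Then the space of all $(a,\nu,R,u)$ with $a\in[a_0,a_1]$ and $(R,u)\in\mathcal M(a,J_\nu)$ is compact.*

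**Proposition 3.2.** *For small $a>0$, the only element of $\mathcal M(a,J_0)$ is $(a,u_a)$, and the linearized operator there is an isomorphism.*

*Proof of Theorem 2.3.* Our equation is a Fredholm section of a Banach bundle over $(0,\infty)\times\mathcal B_a$. A Fredholm section of index zero with compact zero set has a mod 2 Euler number. It is defined by perturbing with finitely many sections which span the cokernels along the zero set. It counts the zeros when they are transverse, and it is unchanged by deformations with compact total zero set.

The flow of a cut-off of $\partial_p$ moves $L_a$ while fixing $N$, and so identifies the sets $\pi_0(\mathcal B_a)$ for all $a>0$. Let $\beta$ be a component of index zero. By Proposition 3.1, its Euler number $e(\beta)$ is defined and depends neither on $a$ nor on $J\in\mathcal J$. By Proposition 3.2, the component $\beta_0$ of $u_a$ has index zero, and $e(\beta)=1$ exactly when $\beta=\beta_0$.

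Composition with $\psi$ preserves $\mathcal B_A$. It identifies the equation for $\psi^*J_0\in\mathcal J$ on $\beta_0$ with the equation for $J_0$ on $\psi\beta_0$. Hence $e(\psi\beta_0)=e(\beta_0)=1$, and so $\psi\beta_0=\beta_0$. □

Both propositions use the monotonicity lemma [Sik94, Propositions 4.3.1 and 4.7.2] in the following form. Fix a compact set $K$, compact families of compatible structures and of properly embedded Lagrangians, and a small radius $\rho$. Consider a compact connected holomorphic curve which passes through $z\in K$ and leaves $B_\rho(z)$, and whose boundary inside this ball lies on one of the Lagrangians. Then its area in the ball is at least a uniform constant $\hbar>0$.

3.1. **A priori bounds.** In this subsection, constants are uniform over the solutions in Proposition 3.1. In particular there is $\kappa>0$ with $|v|_{J_\nu}^2\geq\kappa|v|^2$ for all $v$ and $\nu$.

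**Lemma 3.3.** *There is $T$ such that all solutions stay in $E_0=E\setminus\big((T,\infty)\times Y\big)$.*

*Proof.* Suppose that $u$ meets $\{T+1\}\times Y$ for some large $T$, and translate its part in $[T,T+2]\times Y$ by $-T$. The translation preserves $J_0$, multiplies areas by $e^{-T}$, and takes $L_a$ to $L_{ae^{-T}}$. Since $u$ is connected and meets $N$, it is not confined to a small ball. Monotonicity for $K=\{1\}\times Y$ and the family $(L_b)_{b\in[0,1]}$ gives $ae^{-T}\geq\hbar$. This bounds $T$. □

**Lemma 3.4.** *There is $\delta>0$ such that every loop $u(s,\cdot)$ has length at least $\delta$.*

*Proof.* The norm of $\lambda$ is bounded on $E_0$ by some constant $C$, because it equals $e^{t/2}$ on the negative end. Choose $\rho$ so small that the $5\rho$-neighborhood of $N$ is a relatively compact tubular neighborhood. Suppose that $\ell=u(s,\cdot)$ has length less than $\delta<\rho$. By Stokes' formula, the restriction $v$ of $u$ to $[0,s]\times\mathbb R/\mathbb Z$ has area at most $C\delta$.

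If $v$ stays within distance $4\rho$ of $N$ and $\delta$ is small, then $\ell$ is contractible in the tubular neighborhood. So $u|_{\partial_0}$ is contractible in $N$, which is excluded. Hence $v$ passes through points at distances $\rho$ and $3\rho$ from $N$. The balls of radius $\rho/2$ around these points miss $N$, and one of them misses $\ell$. Monotonicity gives $C\delta\geq\hbar$, which is false for small $\delta$. □

It follows that
$$\int_{[s_0,s_1]\times\mathbb R/\mathbb Z}u^*\omega\ \geq\ \kappa R\delta^2(s_1-s_0), \tag{3.2}$$
and in particular $R\leq a_1/(\kappa\delta^2)$. Let $d>0$ be the distance from $N$ to the union of the $L_a$ with $a\in[a_0,a_1]$. Each path $u(\cdot,\tau)$ has length at least $d$, so (3.1) gives $R\geq\kappa d^2/a_1$. Thus the domain cannot degenerate.

3.2. **Bubbling.** We now prove Proposition 3.1. Take a sequence $(a_k,\nu_k,R_k,u_k)$ of solutions. We may assume that the first three entries converge to $a$, $\nu$ and $R>0$. We measure derivatives with a metric on $E$ which is translation invariant on the negative end.

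If $\max|du_k|$ is bounded, the $u_k$ stay in a compact set because they meet $N$, and elliptic regularity gives a convergent subsequence. Otherwise we rescale around points $z_k$ where the maximum is attained. A subsequence converges to a non-constant holomorphic map $v$ of one of three kinds.

*A half-plane in $E$ with boundary on $N$ or on $L_a$.* Its area is finite. Its boundary stays in a compact set by Lemma 3.3, so it is not proper. A non-proper half-plane of finite area extends to a holomorphic disk [MN16, Proposition A.1(a)]. A disk on $N$ has area zero, so the boundary lies on $L_a$ and $z_k$ approaches $\partial_1$. The area of the disk is then a positive multiple of $a$. But (3.2), applied to $[0,1/2]$, bounds this area by $a-\kappa R\delta^2/2$, a contradiction.

*A plane in $E$.* It has finite area, so it either extends to a sphere or is proper [MN16, Proposition A.1(b)]. Exactness excludes spheres. By Lemma 3.3, a proper plane escapes into the negative end. For a regular value $t_0\ll0$ of $t\circ v$, let $S$ be the compact preimage of $E\setminus((-\infty,t_0)\times Z)$, with outward normal $\mathbf n$. Since $\alpha_-\circ J_0=dt$, we get the contradiction
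$$0<\int_Sv^*\omega=e^{t_0}\int_{\partial S}v^*\alpha_-=e^{t_0}\int_{\partial S}\partial_{\mathbf n}(t\circ v)\leq0 .$$

*A plane in $\mathbb R\times Z$.* This arises, after translation, when $u_k(z_k)$ escapes into the negative end. Choose $t_1$ such that all $J_\nu$ equal $J_0$ for $t\leq t_1$. In this region replace $e^t\alpha_-$ by $\chi(t)\alpha_-$, where $\chi$ is positive, non-decreasing and equal to $e^t$ near $t_1$. The differential of the modified form is non-negative on complex lines, and its integral over $u_k$ is still $a_k$. Since $\chi$ is arbitrary, $v$ has finite Hofer energy. By [Hof93, Theorem 31], a non-constant plane of finite Hofer energy yields a contractible closed Reeb orbit. This contradicts the assumption on $\alpha_-$ and proves Proposition 3.1. □

3.3. **Small annuli.** It remains to prove Proposition 3.2. The compact set $K=(N\cup\Omega)\setminus\operatorname{int}\Omega$ misses $N\cap L_0$. So there is $\rho>0$ such that, for all small $a$, no ball $B_\rho(z)$ with $z\in K$ meets both $N$ and $L_a$. A solution which is not contained in $\Omega$ passes through some $z\in K$, because it is connected and meets $N$. It leaves $B_\rho(z)$, because it meets both Lagrangians. Monotonicity then gives $a\geq\hbar$. Hence all solutions lie in $\Omega$ when $a$ is small.

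In $\Omega$ the equation splits. The component $(x,y)$ has boundary on $\{y=0\}$ and $\{x=0\}$. Its area is zero by Stokes' formula, so it vanishes identically. The other component satisfies
$$\partial_sp=R\,\partial_\tau\theta,\qquad\partial_s\theta=-R\,\partial_\tau p .$$
Thus $p$ is harmonic for the conformal structure of modulus $R$, with boundary values $0$ and $a$, so $p=as$. The degree condition and the normalization give $R=a$ and $\theta=\tau$.

The linearization splits in the same way. Both Cauchy–Riemann operators have constant boundary conditions on an annulus, hence index zero. The variable $R$ adds one to the index and the normalization subtracts one. The $(x,y)$-part has no kernel, by the argument just given. An element of the kernel of the other part satisfies
$$\partial_s\dot p=a\,\partial_\tau\dot\theta+\dot R,\qquad\partial_s\dot\theta=-a\,\partial_\tau\dot p,\qquad\dot p|_{\partial\mathbb A}=0,\qquad\dot\theta(1,0)=0 .$$
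Integrating the first equation over $\mathbb A$ gives $\dot R=0$. Then $\dot p=0$ by the maximum principle, and finally $\dot\theta=0$. So the operator is injective of index zero. □

## 4. FROM GROUPS TO CONTACT SPHERES

There is a finitely presented acyclic group $U$ containing every finitely presented group ([BDM83], see also [Bri20]). By Higman's theorem [Hig61], it contains every finitely generated recursively presented group. We set
$$G=U*U\quad\text{if } n\geq4,\qquad G=\mathbb Z*\mathbb Z\quad\text{if } n=3 .$$
In both cases $G$ has trivial center. For $n\geq4$ we also have $H_1(G)=H_2(G)=0$. Homology is taken with integer coefficients.

**Proposition 4.1.** *For each $n\geq3$ there are a simply connected Weinstein domain $W^{2n}$, a closed connected oriented Lagrangian $N\subset W$ on which the Liouville form vanishes, an open set $V\subset N$ which is exposed in the completion of $W$, and a homomorphism $G\to\pi_0\mathrm{Diff}_c(V)$, $g\mapsto[f_g]$, such that:*

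(a) *$\partial W$ is diffeomorphic to $\mathbb S^{2n-1}$ with its standard almost contact class, and $S^*V$ is not dense in it;*

(b) *for each $g\neq1$ there is an embedded loop $c\subset V$ such that $f_g\circ c$ and $c$ are not freely homotopic in $N$.*

The handles must avoid the whole two-complex along which a summand of $N$ is dragged. For $n\geq5$ general position suffices. The next lemma also makes room in the two lowest dimensions.

**Lemma 4.2.** *There are a closed connected oriented $n$-manifold $N_0$, a finite connected complex $P$ with $\pi_1(P)=G$, and a $\pi_1$-injective piecewise linear map $\iota\colon P\to N_0$ with the following properties. We write $O$ for the complement of a closed regular neighborhood of $\iota(P)$.*

1. *The bundle $\iota^*TN_0$ is trivial. The groups $H_j(N_0)$ vanish for $0<j<n$, except that $H_2(N_0)$ may be a non-zero free group when $n=4$.*
2. *The set $O$ is connected and $H_2(O)\to H_2(N_0)$ is onto.*
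3. *There is a surjection $q$ from $\pi_1(O)$ to a finitely presented group $Q$ which is an isomorphism on $H_1$ and whose kernel maps onto $\pi_1(N_0)$.*
4. *The kernel of $H_2(O)\to H_2(N_0)$ maps onto $H_2(Q)$.*

*Proof.* For $n\geq4$, let $P$ be a finite presentation complex of $G$.

*The case $n\geq5$.* By Kervaire's theorem [Ker69], a finitely presented group with $H_1=H_2=0$ is the fundamental group of a smooth homology $n$-sphere. Let $N_0$ be such a sphere for $G$, and let $\iota$ be an embedding which is an isomorphism on $\pi_1$. Since $w_2(N_0)=0$, the bundle $\iota^*TN_0$ is trivial. General position gives $\pi_1(O)=G$, and we take $Q=1$.

*The case $n=4$.* Let $N_0$ be the boundary of a smooth regular neighborhood of $P$ in $\mathbb R^5$. It is stably parallelizable and has fundamental group $G$. As $G$ is perfect, (1) holds for any $\iota$. Choose $\iota$ inducing the identity on $\pi_1$.

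The group $H_2(P)$ is a direct summand of the group $C_2(P)$ of cellular chains. So $\iota_*$ extends to a homomorphism $h\colon C_2(P)\to H_2(N_0)$. Since $H_2(G)=0$, every class in $H_2(N_0)$ is spherical. We modify $\iota$ on each $2$-cell $e$ by a sphere representing $-h(e)$, and obtain $\iota_*=0$ on $H_2(P)$. We then put $\iota$ in general position, so that it is injective except for transverse double points inside the $2$-cells. Following Casson, we use finger moves to make any two distinct $2$-cells intersect.

The image $\iota(P)$ is homotopy equivalent to a wedge of $P$ with circles. Hence $H^2(\iota(P))=\operatorname{Hom}(H_2(P),\mathbb Z)$, and the restriction $H^2(N_0)\to H^2(\iota(P))$ vanishes. By duality, so does $H_2(N_0)\to H_2(N_0,O)$. Since $\iota(P)$ has codimension two, $O$ is connected, and (2) follows.

By general position, $\pi_1(O)\to G$ is onto, and its kernel is normally generated by the meridians $m_i$ of the $2$-cells. Let $q$ be the abelianization map. Because $G$ is perfect, (3) holds and the $m_i$ generate $Q$. The group $H_2(Q)=\Lambda^2Q$ is generated by the classes $m_i\wedge m_j$ with $i\neq j$. Up to sign, such a class is the image of the linking torus at an intersection point of the two cells. This torus lies in a ball of $N_0$, which proves (4).

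*The case $n=3$.* Let $S$ be a homology sphere containing a knot of infinite order in $\pi_1(S)$, for instance the Brieskorn sphere $\Sigma(2,3,7)$. Put $N_0=S\#S$. Let $P$ consist of the two copies of the knot, joined by an arc which crosses the separating sphere once. Then $\pi_1(O)$ is the free product of the two knot groups. Abelianizing each factor gives $q\colon\pi_1(O)\to\mathbb Z*\mathbb Z$. Property (3) holds because $\pi_1(S)$ is perfect. The other properties are clear, since $H_2(N_0)=H_2(Q)=0$. □

*Proof of Proposition 4.1.* Let $V_0$ be an open regular neighborhood of $\iota(P)$ whose closure misses that of $O_0=O$. Let $(N_1,V_1,O_1)$ be a second copy of these data. Form $N=N_0\#N_1$ using disks $D_i\subset V_i$ around the base points, and put $V=V_0\#V_1$.

*The action.* The space of embeddings of $D_0$ into $V_0$ is weakly equivalent to the frame bundle $\mathrm{Fr}(V_0)$. A trivialization of $\iota^*TN_0$ lifts $\iota$ to this bundle. Together with isotopy extension, this gives the disk-pushing homomorphism
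$$G\to\pi_1\mathrm{Fr}(V_0)\to\pi_0\mathrm{Diff}_c(V_0\setminus D_0)\to\pi_0\mathrm{Diff}_c(V).$$
On $\pi_1(N)=\pi_1(N_0)*\pi_1(N_1)$, the map $f_g$ conjugates the first factor by $g$ and fixes the second.

Given $g\neq1$, choose $\gamma_0\in G\subset\pi_1(N_0)$ which does not commute with $g$, and a non-trivial $\gamma_1\in G\subset\pi_1(N_1)$. Represent $\gamma_0\gamma_1$ by an embedded loop $c\subset V$. The cyclically reduced words $\gamma_0\gamma_1$ and $(g\gamma_0g^{-1})\gamma_1$ are not conjugate in the free product. This proves (b).

We now attach Weinstein handles to the disk cotangent bundle $X=D^*N$. All of them will miss $S^*N|_{\overline V}$, so $V$ stays exposed and $S^*V$ is not dense in the boundary. We use the $h$-principle for isotropic immersions, together with the fact that generic isotropic immersions are embeddings [CE12, Chapter 7]. It shows that, in any open subset of a contact manifold of dimension at least five with $c_1=0$, each circle or $2$-sphere is homotopic to an embedded isotropic one with trivial symplectic normal bundle.

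*Killing $\pi_1$.* Put $A_i=S^*N|_{O_i}$, so that $\pi_1(A_i)=\pi_1(O_i)$. For $i=0,1$, attach $2$-handles along finitely many isotropic circles in $A_i$ which normally generate $\ker q$. The symplectic normal bundles have complex rank $n-2\geq1$, so we can choose framings for which a trivialization of the canonical bundle of $X$ extends. The resulting domain $X_1$ has $c_1=0$, and it is simply connected by (3).

*Killing $H_2$.* Let $T_i$ be the union of $A_i$ with its $r$ handles, and let $A_i'\subset\partial X_1$ be the result of the surgery on $A_i$. Denote by $H^{(i)}$ the image of $H_2(T_i)$ in $H_2(X_1)$. By (3), the attaching circles are null-homologous in $A_i$. With (2), this gives
$$H_2(X_1)=H^{(0)}\oplus H^{(1)},\qquad H^{(i)}\cong H_2(N_i)\oplus\mathbb Z^r .$$

We claim that every class in $H^{(i)}$ is represented by a sphere in $A_i'$. Since $\pi_1(T_i)=Q$, we have Hopf's exact sequence
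$$\pi_2(T_i)\to H_2(T_i)\to H_2(Q)\to0 .$$
The bundle $A_i\to O_i$ has a section because $O_i$ is an open manifold. By (4), any class in $H_2(T_i)$ can therefore be made spherical by adding a class which vanishes in $H_2(X_1)$. Up to homotopy, $T_i$ is obtained from $A_i'$ by attaching cells of dimension $2n-2\geq4$. So the sphere can be moved into $A_i'$, as claimed.

Attach $3$-handles along disjoint isotropic spheres in $A_0'$ and $A_1'$ representing bases of $H^{(0)}$ and $H^{(1)}$. By (1), the result $X_2$ is $(n-1)$-connected, and $H_n(X_2)\cong\mathbb Z$ is generated by $[N]$.

*Making the boundary a homotopy sphere.* Choose $z\in N$ outside the closures of $V$, $O_0$ and $O_1$. Attaching an $n$-handle along $S_z^*N$ plumbs a Lagrangian sphere to $N$. By attaching further handles along boundaries of cocores, we can plumb any tree $\Delta$ of Lagrangian spheres to $N$ at a chosen vertex $v$. Writing $\det$ for the determinant of an intersection form, the new domain $X_3$ satisfies
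$$\det X_3=(N\cdot N)\det\Delta\pm\det(\Delta\setminus v).$$
For odd $n$, let $\Delta$ be a single vertex. For even $n$, let $\Delta$ be the affine diagram $\widetilde E_8$, with $v$ chosen so that $\Delta\setminus v=E_8$. In both cases $\det\Delta=0$ and $\det(\Delta\setminus v)=1$. So $X_3$ is $(n-1)$-connected with unimodular intersection form. Its boundary $\Sigma$ is simply connected because $n\geq3$, and hence is a homotopy sphere.

*Making it standard.* By [BCS14, Theorem 1.2], a closed almost contact manifold of dimension at least five is Stein fillable if and only if a certain bordism class vanishes. This class depends only on the underlying stably complex manifold, and it changes sign when that manifold is replaced by its opposite. Consequently the opposite $-\Sigma$ of the stably complex manifold $\Sigma$ has a Stein filling. So does every stably trivial almost contact structure on $\mathbb S^{2n-1}$.

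Take the boundary connected sum of $X_3$ with a filling of $-\Sigma$. The new boundary is $\Sigma\#(-\Sigma)=\mathbb S^{2n-1}$, with a stably trivial almost contact structure. Such structures form a group under connected sum. One more boundary connected sum, with a filling of the inverse structure, gives $W$. The added fillings are simply connected because their boundaries are. □

## 5. PROOF OF THE MAIN THEOREMS

Formal triviality in Theorem 1.1 will come from the following fact.

**Observation 5.1.** *Let $B$ be the interior of a smooth closed ball in a contact manifold $(M,\xi')$, and let $G\to\pi_0\mathrm{Diff}_c(B,\xi')$ be a homomorphism. Then the second derived subgroup $G''$ maps to formally trivial classes.*

*Proof.* The group $\pi_0\mathrm{Diff}_c(B)$ is abelian, because supports can be made disjoint. So a contactomorphism $\varphi$ representing an element of $G'$ is joined to the identity by a smooth isotopy $\varphi_s$ supported in $B$. The loop $\varphi_s^*\xi'$ lies in the space $\mathcal A$ of almost contact structures which equal $\xi'$ outside a compact subset of $B$. This space is weakly equivalent to $\Omega^{2n-1}\big(SO(2n-1)/U(n-1)\big)$, so $\pi_1(\mathcal A,\xi')$ is abelian.

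The class of the loop is well defined modulo the image $I$ of $\pi_1\mathrm{Diff}_c(B)$. For a product $\varphi\circ\varphi'$, the isotopy $\varphi_s$ followed by $\varphi\circ\varphi'_s$ yields the concatenation of the two loops. We thus get a homomorphism $G'\to\pi_1(\mathcal A,\xi')/I$, and it vanishes on $G''$. For an element of $G''$ we can therefore correct $\varphi_s$ by a loop of diffeomorphisms so that $\varphi_s^*\xi'$ becomes contractible in $\mathcal A$. □

*Proof of Theorem 1.1.* Let $C$ be a Liouville filling of $M$ or, in the hypertight case, the trivial cobordism given by a contact form without contractible Reeb orbits. Join $C$ to the domain $W$ of Proposition 4.1 by a Weinstein $1$-handle. Place one foot inside a Darboux ball $D$ of the positive boundary $M$, and the other away from the closure of $S^*V$. The completion $E$ satisfies the assumptions of Section 2, and $V$ is exposed in $E$.

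The positive boundary is the contact connected sum of $M$ and $\partial W$. By Proposition 4.1(a), we can identify it with $(M,\xi')$, where $\xi'$ equals $\xi$ outside $D$ and is homotopic to $\xi$ through almost contact structures with the same property. (The homotopy on the sphere can be made constant on the ball used for the sum, since $SO(2n-1)/U(n-1)$ is simply connected.) Liouville and Stein fillability are preserved by this connected sum.

The set $S^*V$ lies in the interior of $D$, so $g\mapsto[\varphi_{f_g}]$ is a homomorphism $G\to\pi_0\mathrm{Diff}_c(\operatorname{int}D,\xi')$. For $g\neq1$, Theorem 2.1 and Proposition 4.1(b) show that $\varphi_{f_g}$ is not symplectically pseudo-isotopic to the identity of $M$. By Observation 5.1, we obtain an exotic embedding of $G''$.

For $n\geq4$ the group $G$ is perfect, so $G''=G$ contains every finitely generated recursively presented group. For $n=3$, $G''$ is a non-trivial normal subgroup of infinite index in $\mathbb Z*\mathbb Z$, so it is free of countably infinite rank. □

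*Remark* 5.2. The proof applies whenever there is an exact cobordism to $(M,\xi)$ from an empty or hypertight manifold. On the other hand, suppose that $\xi$ has an overtwisted disk outside $D$. By the parametric $h$-principle of [BEM15], the loops in Observation 5.1 then contract through contact structures. Gray's theorem shows that in this case $G''$ maps trivially to $\pi_0\mathrm{Diff}(M,\xi')$.

*Proof of Theorem 1.3.* We keep the notation above, with $C$ a Weinstein filling of $M$. Since $n\geq3$ and $W$ is simply connected, $\pi_1(M)$, $\pi_1(C)$, $\pi_1(E)$ and the fundamental group of the end of $E$ are all identified.

*The action.* The space of contact embeddings of $D$ into $(M,\xi)$ is weakly equivalent to the unitary frame bundle of $\xi$. This is the parametric form of the contact disk theorem [Gei08, Section 2.6.2]. As $c_1(\xi)=0$, the frame bundle has a section over the $2$-skeleton of $M$. Contact isotopy extension then gives a homomorphism
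$$\pi_1(M)\to\pi_0\mathrm{Diff}_c(M\setminus D,\xi)\to\pi_0\mathrm{Diff}(M,\xi').$$
The image of $g$ is represented by the end $\varphi=\varphi_1$ of a $\xi$-contact isotopy $\varphi_s$ which shrinks $D$, carries it along a loop, and expands it again. We may assume that $\varphi_s$ is supported near the union of $D$ and the loop.

Let $\xi_\nu$ be the homotopy from $\xi$ to $\xi'$, which is constant outside $D$. Each $\xi_\nu$ is preserved by $\varphi$. So $\varphi_s^*\xi_\nu$ is a free homotopy from a constant loop to the loop $\varphi_s^*\xi'$, and $\varphi$ is formally trivial.

*The obstruction.* Lift $\varphi_s$ to the symplectization of $M$ inside the completion of $C$, and cut off its Hamiltonian deep inside $C$. The time-one map equals $\hat\varphi$ for $t\geq-1$, and so it is the identity near $[0,\infty)\times D$. It therefore defines a symplectomorphism $\Phi$ of $E$ which is the identity on $W$ and on the $1$-handle, and which induces $\varphi$ at infinity.

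Choose an embedded loop $c\subset V$ which is not contractible in $N$, and put $z_0=c(0)$. By construction, $\Phi$ acts on $\pi_1(E,z_0)$ as conjugation by $g$. Suppose that $\varphi$ is symplectically pseudo-isotopic to the identity. Apply Lemma 2.2 to a compact deformation retract of $E$ containing $N$. We get a compactly supported $\psi$ which fixes $N$ pointwise and also acts as conjugation by $g$.

For large $A$, the path $\sigma=u_A(\cdot,0)$ joins $z_0$ to a point $z_1$ of a half-cylinder $[T,\infty)\times Y$ on which $\psi$ is the identity. Hence $\psi$ acts trivially on $\pi_1(E,z_1)$. By Theorem 2.3, the paths $\psi\circ\sigma$ and $\sigma$ differ, up to homotopy with fixed ends, by a loop in $N$ and a loop in $L_A$. Both loops are contractible in $E$, because $N\subset W$ and $\pi_1(L_A)$ is generated by a loop homotopic to $c$. So $\psi$ acts trivially on $\pi_1(E,z_0)$ too. Thus $g$ is central, and $g=1$.

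*Conjugacy.* Let $h$ be a contactomorphism of $\xi$ which moves $D$ off the support of the isotopy $\varphi_s$. Then $h^{-1}\varphi_sh$ preserves $\xi$ and is supported outside $D$, so it is a contact isotopy of $\xi'$. Its end is conjugate to $\varphi$ by the diffeomorphism $h$. For $g\neq1$ no contactomorphism of $\xi'$ can replace $h$, since the identity component is a normal subgroup. □

*Proof of Corollary 1.4.* Attach Weinstein $1$- and $2$-handles to the ball $B^{2n}$ according to a presentation of $U*U$, with framings chosen so that $c_1=0$. The boundary $M$ has fundamental group $U*U$, so Theorem 1.3 shows that (1) implies (3). Clearly (3) implies (2), and (2) implies (1) by Theorem 1.2. □

## APPENDIX A. RECURSIVE PRESENTATIONS

Theorem 1.2 holds because the existence of a contact isotopy can be certified by a finite computation.

By Nash's theorem [Nas52], we may take $M$ to be a smooth semialgebraic submanifold of some $\mathbb R^m$. The construction uses only polynomial approximation, so the defining polynomials can be chosen with rational coefficients. The nearest point retraction $\pi$ from a tubular neighborhood of rational radius is then also semialgebraic over $\mathbb Q$. By approximation and Gray's theorem, we may assume that $\xi=\ker\alpha$, where $\alpha$ is the restriction of a polynomial $1$-form with rational coefficients.

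Let $\mathcal U$ be the set of diffeomorphisms $\psi$ such that
$$\alpha_s=(1-s)\alpha+s\,\psi^*\alpha$$
is a contact form for all $s\in[0,1]$. This set is $C^2$-open and contains $\mathrm{Diff}(M,\xi)$. For $\psi\in\mathcal U$, let $\chi_s$ be the Gray isotopy of $\alpha_s$, generated by a vector field tangent to $\ker\alpha_s$. Put $r(\psi)=\psi\circ\chi_1$. Then $r\colon\mathcal U\to\mathrm{Diff}(M,\xi)$ is a retraction, continuous in the $C^\infty$-topology.

Call a smooth map **computable** if an algorithm produces, for each $k$, a rational polynomial map at $C^k$-distance at most $2^{-k}$ from it. Compositions of computable maps are computable, by a uniform procedure. Smooth maps on $M$ which are semialgebraic over $\mathbb Q$ are computable, by Tarski's decision procedure. So is the time-one map of a smooth time-dependent vector field of this kind, by Picard iteration for the flow and its variational equations.

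**Lemma A.1.** *Every component of $\mathrm{Diff}(M,\xi)$ contains a computable map.*

*Proof.* Given $\varphi$, choose a rational polynomial map $P$ so close to $\varphi$ that the path $\pi\circ((1-s)\varphi+sP)$ lies in $\mathcal U$. Applying $r$ joins $\varphi$ to $r(\pi\circ P)$ through contactomorphisms. Both $\pi\circ P$ and its Gray vector field are semialgebraic over $\mathbb Q$, so $r(\pi\circ P)$ is computable. □

*Proof of Theorem 1.2.* Choose computable representatives of a finite symmetric generating set of the subgroup. Each word $w$ then gives a computable contactomorphism $\varphi_w$.

A *certificate* for $w$ is a finite sequence of rational polynomial maps $P_1,\dots,P_l$ such that the polygonal path through $\mathrm{Id},P_1,\dots,P_l,\varphi_w$ stays in the tubular neighborhood and projects under $\pi$ to a path in $\mathcal U$. If a certificate exists, applying $r$ gives a contact isotopy from the identity to $\varphi_w$. Conversely, since $\mathcal U$ is open, subdividing and approximating such an isotopy gives a certificate.

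A local diffeomorphism of $M$ which is homotopic to the identity is a diffeomorphism. Being a certificate therefore amounts to finitely many strict inequalities on $2$-jets, required to hold over compact sets. If they hold, a sufficiently precise approximation of $\varphi_w$ confirms it in finite time. Running through all words, sequences and precisions, we enumerate exactly the words which are trivial in $\pi_0\mathrm{Diff}(M,\xi)$. So the subgroup has a recursively enumerable set of relations, which means that it is recursively presented. □

## REFERENCES

[BCS14] J. Bowden, D. Crowley, and A. Stipsicz, *The topology of Stein fillable manifolds in high dimensions I*, Proc. Lond. Math. Soc. **109** (2014), 1363–1401.

[BDM83] G. Baumslag, E. Dyer, and C. F. Miller III, *On the integral homology of finitely presented groups*, Topology **22** (1983), 27–46.

[BEM15] M. S. Borman, Y. Eliashberg, and E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. **215** (2015), 281–361.

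[Bri20] M. Bridson, *The homology of groups, profinite completions, and echoes of Gilbert Baumslag*, Elementary theory of groups and group rings, and related topics, De Gruyter, 2020, pp. 11–28.

[CE12] K. Cieliebak and Y. Eliashberg, *From Stein to Weinstein and back*, Amer. Math. Soc. Colloq. Publ., vol. 59, 2012.

[Eli92] Y. Eliashberg, *Contact 3-manifolds twenty years since J. Martinet's work*, Ann. Inst. Fourier **42** (1992), 165–192.

[ES21] T. Ekholm and V. Shende, *Colored HOMFLYPT counts holomorphic curves*, arXiv:2101.00619.

[FM22] E. Fernández and J. Muñoz-Echániz, *Exotic Dehn twists on sums of two contact 3-manifolds*, arXiv:2211.16664.

[Gei08] H. Geiges, *An introduction to contact topology*, Cambridge University Press, 2008.

[Gir18] F. Gironella, *Examples of contact mapping classes of infinite order in all dimensions*, arXiv:1809.07762.

[GL00] D. Gatien and F. Lalonde, *Holomorphic cylinders with Lagrangian boundaries and Hamiltonian dynamics*, Duke Math. J. **102** (2000), 485–511.

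[Hig61] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London Ser. A **262** (1961), 455–475.

[Hof93] H. Hofer, *Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three*, Invent. Math. **114** (1993), 515–563.

[Kea17] A. Keating, *On symplectic stabilisations and mapping classes*, arXiv:1711.09871.

[Ker69] M. Kervaire, *Smooth homology spheres and their fundamental groups*, Trans. Amer. Math. Soc. **144** (1969), 67–72.

[LZ15] S. Lanzat and F. Zapolsky, *On the contact mapping class group of the contactization of the $A_m$-Milnor fiber*, arXiv:1511.00879.

[McL11] M. McLean, *Computability and the growth rate of symplectic homology*, arXiv:1109.4466.

[MN16] P. Massot and K. Niederkrüger, *Examples of non-trivial contact mapping classes in all dimensions*, Int. Math. Res. Not. (2016); arXiv:1504.03366.

[Nas52] J. Nash, *Real algebraic manifolds*, Ann. of Math. **56** (1952), 405–421.

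[Sei08] P. Seidel, *A biased view of symplectic cohomology*, Current developments in mathematics 2006, International Press, 2008; arXiv:0704.2055.

[Sik94] J.-C. Sikorav, *Some properties of holomorphic curves in almost complex manifolds*, Holomorphic curves in symplectic geometry, Progr. Math., vol. 117, Birkhäuser, 1994, pp. 165–189.
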